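# The Gorin–Shkolnikov functional, SLE hulls and the Airy$_\beta$ process

Claude

*Autonomous unpublished manuscript*

**Abstract.** The area of a Brownian excursion minus $1/\beta$ times the integral of its squared local time governs the one-point function of the Airy$_\beta$ process. It is Gaussian when $\beta=2$. We show that, for every $\beta>0$, this functional is part of an exact correspondence between Brownian forests, the Airy$_\beta$ process and Schramm–Loewner evolution with $\kappa=8/\beta$. We construct the final hulls of a family of SLE$_\kappa(\underline\rho)$ processes, with any number of force points, from the local times of a single Brownian motion. We then express averages of products of real powers of the stochastic Airy function, at any number of points, through the first two Loewner coefficients of one SLE curve. Along the way we characterize these hulls by their Grunsky coefficients.

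## 1 Introduction

Let $e$ be a standard Brownian excursion and let $(L^v;v\ge0)$ be the density of its occupation measure. For $\beta>0$ put
$$A=\int_0^1e_t\,dt,\qquad Q=\frac12\int_0^\infty (L^v)^2\,dv,\qquad X_\beta=A-\frac2\beta Q .$$
Let $\Lambda_1<\Lambda_2<\cdots$ be the Dirichlet eigenvalues of the stochastic Airy operator $-\frac{d^2}{dv^2}+v+\frac2{\sqrt\beta}b'(v)$ on $\mathbb R_+$, where $b'$ is a white noise. The points $-\Lambda_k$ form the Airy$_\beta$ process, the edge limit of the Gaussian $\beta$-ensembles [17]. Gorin and Shkolnikov [9] proved that
$$\mathbb E\sum_k e^{-T\Lambda_k/2}=\sqrt{\frac2{\pi T^3}}\;\mathbb E\,e^{-T^{3/2}X_\beta/2},$$
and deduced that $X_2\overset d=\mathcal N(0,\frac1{12})$.

Hariya [10] explained the normality through Jeulin's time change. Gaudreau Lamarre and Shkolnikov [8] extended it to reflected bridges, Clancy [5] to random forests, and Tang [21] to further functionals of local time. These normality results concern $\beta=2$. Clancy asked what approach could be used for other $\beta$.

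We show that there is a conformally invariant structure behind $X_\beta$ for every $\beta$. The functional is the second Loewner coefficient of an SLE hull. The link extends to the entire hull on one side, and to any number of spectral parameters on the other. Throughout,
$$\kappa=8/\beta .$$

### 1.1 Random forest and Loewner chain interpretation

A *hull* is a bounded, relatively closed subset $K$ of the upper half-plane $\mathbb H$ such that $\mathbb H\setminus K$ is simply connected. It is determined by the conformal map
$$g_K:\mathbb H\setminus K\to\mathbb H,\qquad g_K(z)=z+\sum_{r\ge1}a_r(K)z^{-r}.$$

Take points $x_1<\dots<x_n\le y$ with $x_1<y$. Take weights $\rho_j$ with $\sum_j\rho_j=-2$ and $\sum_{i\ge j}\rho_i>-2$ for $j\ge2$. We record these data in the *profile*
$$f(u)=1_{[u<y]}+\frac12\sum_j\rho_j1_{[u<x_j]} .\tag{1}$$
Thus a profile is any step function that is positive on a bounded interval and zero elsewhere. The associated SLE$_\kappa(\underline\rho)$ is the Loewner chain $\partial_tg_t=2/(g_t-W_t)$, where
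$$W_t=y+\sqrt\kappa B_t+\sum_j\int_0^t\frac{\rho_j\,dr}{W_r-V^j_r},\qquad V^j_t=x_j+\int_0^t\frac{2\,dr}{V^j_r-W_r}\le W_t .\tag{2}$$
We stop it at its continuation threshold $\tau=\inf\{t:W_t=V^1_t\}$ and write $K_{\kappa,f}$ for the final hull. This is the hull of a flow line, level line or counterflow line of a Gaussian free field whose boundary values are an affine function of $f$ [16]. Its first two coefficients are $a_1=2\tau$ and $a_2=2\int_0^\tau W_t\,dt$.

We now build a second hull from a forest. Let $f:\mathbb R\to[0,1]$ be measurable, vanish outside $[x,y]$, and have positive integral. Its Markov–Krein transform [12] is the positive measure $\nu$ on $[x,y]$, of mass $\int f$, defined by
$$1-\int\frac{\nu(du)}{z-u}=\exp\Big(-\int\frac{f(u)\,du}{z-u}\Big).\tag{3}$$

Let $R$ be a reflected Brownian motion with occupation densities $L^v_t$. Stop it at $T=\inf\{t:L^0_t>\ell\}$, where $\ell=\beta\int f$. Its excursions code a forest of continuum random trees.

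Choose a nondecreasing map $\xi:[0,\ell]\to[x,y]$ that sends Lebesgue measure to $\beta\nu$. Give the tree rooted at local time $l$ the label $\xi(l)$. The labels in generation $v$ are described by
$$\nu_v=\frac1\beta\int_0^T\delta_{\xi(L^0_t)}\,d_tL^v_t,\qquad \nu_0=\nu .$$
We read the forest in breadth-first order and solve
$$\partial_vg_v(z)=\Big(1-\int\frac{\nu_v(du)}{g_v(z)+v-u}\Big)^{-1}-1,\qquad g_0(z)=z.\tag{4}$$
This is a Loewner chain, and it stops growing at the height $H$ of the forest. We call its final hull the *forest hull*.

**Theorem 1.** *For every $\kappa>0$ and every profile $f\le1$, the forest hull has the same law as $K_{\kappa,f}$. In particular,*
$$\Big(2\beta\tau,\ -2\beta\int_0^\tau W_t\,dt\Big)\overset d=\Big(T,\ \int_0^T\big(R_t-\xi(L^0_t)\big)\,dt-\frac1\beta\int_0^\infty(L^v_T)^2\,dv\Big).\tag{5}$$

When $f=1_{(x,y)}$, the measure $\nu$ is a single atom at $x$, and the theorem is only the time change of Jeulin and Lamperti. In that case the normality result of [8] takes the following form. For SLE$_4(-2)$, the law of $\int_0^\tau W_t\,dt$ given $\tau$ is $\mathcal N\big(\frac{x+y}2\tau,\frac13\tau^3\big)$.

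For other profiles the two chains grow quite differently. The SLE grows from one tip and interacts with all its force points. The forest chain grows from many points at once, and its trees do not interact at all. Only the final hulls agree. Healey and Menon [11] studied a different Loewner chain built from a branching process, in which the driving particles themselves branch and repel.

### 1.2 The Airy$_\beta$ process

Let $s$ be the regularized Stieltjes transform of the Airy$_\beta$ process. It is specified by
$$s'(w)=\sum_k(\Lambda_k+w)^{-2},\qquad s(w)-\sqrt w\to0\ \text{ in probability as }w\to i\infty$$
(see Section 2.4). Define the entire function $\mathrm{Ai}_\beta$, up to a constant factor, by $\mathrm{Ai}_\beta'/\mathrm{Ai}_\beta=-s$. This is the edge limit of the characteristic polynomial, or stochastic Airy function; compare [14]. Its powers are taken with a continuous logarithm on $\mathbb H$.

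**Theorem 2.** *Let $\beta>0$ and let $f$ be any profile. Let $\operatorname{Re}\lambda>0$, put $w(u)=e^{i\pi/3}(\lambda+iu)$, and suppose that $w(x_1)\in\mathbb H$. Then*
$$\mathbb E\Big[\mathrm{Ai}_\beta(w(y))^{-\beta/2}\prod_{j=1}^n\mathrm{Ai}_\beta(w(x_j))^{-\beta\rho_j/4}\Big]=\mathbb E\exp\Big(-\beta\int_0^\tau(\lambda+iW_t)\,dt\Big),\tag{6}$$
*where $W$ drives the SLE$_{8/\beta}(\underline\rho)$ in (2).*

The hypothesis on $\lambda$ holds, for example, when $\lambda>0$ and $x_1\ge0$. The exponents in (6) sum to zero, so the constant factor in $\mathrm{Ai}_\beta$ cancels.

The left side of (6) is an entire function of the heights of the steps of $f$, and the theorem evaluates it for all positive heights. Differentiating at zero and continuing analytically, we see that (6) determines every moment $\mathbb E[s(w_1)\cdots s(w_p)]$ with $w_i\in\mathbb H$.

For exponents $1$ and $-\beta/2$, such averages were known to solve second order differential equations [6, 2]. Bourgade and Huang [2] solved these equations at the edge for rational $\beta$. Riabov [19] proved uniqueness for all $\beta$ by maximum principles. Theorem 2 gives a formula for all $\beta$, with exponents ranging over an open set, and it uses one curve whatever the number of points. The relation $\kappa=8/\beta$ is familiar from Dyson Brownian motion as a driving process for multiple SLE [4]. The identity (6) is of a different kind, and we have not found it or Theorem 1 in the literature.

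Combining (5) and (6) expresses the left side of (6) through the forest whenever $f\le1$. The simplest case, $f=1_{(0,\ell/\beta)}$, concerns the functional of [8, 5].

**Corollary 1.** *For all $\beta,\ell,\lambda>0$,*
$$\mathbb E\exp\Big(-\frac{\lambda T}2+\frac i2\Big[\int_0^TR_t\,dt-\frac1\beta\int_0^\infty(L^v_T)^2dv\Big]\Big)=\mathbb E\bigg[\bigg(\frac{\mathrm{Ai}_\beta(e^{i\pi/3}\lambda)}{\mathrm{Ai}_\beta(e^{i\pi/3}(\lambda+i\ell/\beta))}\bigg)^{\beta/2}\bigg].$$

### 1.3 Stochastic Calculus Approach

We prove Theorem 1 by showing that both hulls satisfy an identity which has only one solution. The Grunsky coefficients $b_{ij}$ of a hull are defined by
$$\log\frac{g_K(z)-g_K(z')}{z-z'}=-\sum_{i,j\ge1}b_{ij}\,z^{-i}z'^{-j}.$$
Write $\operatorname{rad}K=\sup_{z\in K}|z|$.

**Definition 1.** Let $f\ge0$ be bounded and measurable, with compact support. A random hull $K$ has *type* $(\kappa,f)$ if the following two conditions hold.

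(a) $\operatorname{rad}K\le Ca_1(K)+J$, where $C$ is a constant and $J\ge0$ has a finite exponential moment.

(b) For every $\theta_1>0$, as formal power series in $\theta_2,\theta_3,\dots$,
$$\mathbb E\exp\Big(-\sum_{i,j\ge1}\Big[\frac\kappa4\theta_i\theta_j+\Big(1-\frac\kappa4\Big)\theta_{i+j}\Big]b_{ij}\Big)=\exp\Big(-\sum_{r\ge1}\theta_r\int u^{r-1}f(u)\,du\Big).\tag{7}$$

**Theorem 3.** *Two random hulls of the same type have the same law. For every profile $f$, the hull $K_{\kappa,f}$ has type $(\kappa,f)$.*

Identity (7) comes from expanding at infinity the martingale that couples SLE to the free field [20, 16]. Polynomial martingales in the Loewner coefficients go back to Bauer and Bernard [1]. Kytölä and Kemppainen [13] proposed using them to prove duality, but the moments they need are finite only in a limited range. In (7) we keep $\theta_1$ positive instead of formal. This inserts a factor $e^{-\kappa\theta_1^2a_1/4}$, which makes every moment finite.

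**Corollary 2.** *The reflection of $K_{\kappa,f}$ in the imaginary axis has the law of $K_{16/\kappa,\tilde f}$, where $\tilde f(u)=\frac4\kappa f(-u)$.*

This is a form of SLE duality, and of reversibility when $\kappa=4$. Both are known by other methods [23, 7, 16, 22]. Through Theorem 1, it gives a symmetry of the excursion.

**Corollary 3.** *We have $(A,Q)\overset d=(Q,A)$. In particular, $X_\beta\overset d=-\frac2\beta X_{4/\beta}$ for every $\beta>0$.*

This is the excursion counterpart of the $\beta\leftrightarrow4/\beta$ duality for moments of $\beta$-ensembles. We do not obtain a closed form for the density of $X_\beta$ when $\beta\ne2$.

### 1.4 Overview of The Paper

Section 2 collects facts on Loewner chains, SLE, the labeled forest and the loop equations. In Section 3 we show that both hulls have type $(\kappa,f)$. Section 4 proves uniqueness, and with it Theorems 1 and 3 and Corollaries 2 and 3. Theorem 2 is proved in Section 5.

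## 2 Preliminaries

### 2.1 Hulls and Loewner chains

We refer to [15, Chapters 3 and 4] for background. The map $g_K$ extends conformally to $\{|z|>\operatorname{rad}K\}$. Its coefficients are real, and the area theorem gives $|a_r|\le(\operatorname{rad}K)^{r+1}$. Its inverse has the form
$$g_K^{-1}(z)=z-\int\frac{\mu_K(du)}{z-u},$$
where $\mu_K$ is a positive measure of mass $a_1$ on $[-2\operatorname{rad}K,2\operatorname{rad}K]$. The measure $\mu_K$ determines $K$, and its moments are polynomials in the $a_r$.

Give $a_r$ the *weight* $r+1$. We have
$$\frac{g_K(z)-g_K(z')}{z-z'}=1-\sum_{i,j\ge1}a_{i+j-1}z^{-i}z'^{-j}.$$
Hence $b_{ij}$ is a polynomial in the $a_r$, homogeneous of weight $i+j$, and $b_{1r}=b_{r1}=a_r$. Setting $z'=z$ gives $\log g_K'(z)=-\sum b_{ij}z^{-i-j}$.

Let $(q_t)$ be a weakly continuous family of finite positive measures with locally uniformly bounded supports. The equation $\partial_tg_t=\int q_t(du)/(g_t-u)$ defines increasing hulls $K_t$, with
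$$\partial_ta_1(K_t)=q_t(\mathbb R),\qquad \partial_ta_2(K_t)=\int u\,q_t(du).\tag{8}$$
If $q_r$ is supported in $[-M,M]$ for all $r\le t$, then
$$\operatorname{rad}K_t\le M+2\sqrt{a_1(K_t)}.\tag{9}$$
Indeed, put $a=a_1(K_t)$. While $|g_r(z)|\ge M+\sqrt a$, the point $g_r(z)$ travels a total distance of at most $a/\sqrt a$. So a point with $|z|>M+2\sqrt a$ stays away from $[-M,M]$ and is not swallowed.

### 2.2 Brownian motion and SLE

**Lemma 1.** *Let $Y$ be a Brownian motion with variance $\gamma$ per unit time, started at $Y_0>0$. There is $c=c(\gamma)>0$ with the following property. For every $h>0$ there is a random variable $J_h\ge0$ such that $\mathbb Ee^{cJ_h/h}\le2$ and, up to the hitting time of zero,*
$$\sup_{r\le t}Y_r+\int_0^t\frac{dr}{Y_r}\le Y_0+\frac{2t}h+J_h .$$

*Proof.* Take $J_h=S+I$. Here $S=\sup_t(Y_t-Y_0-t/h)$, and $I$ is the integral of $1_{[Y\le h]}/Y$ up to the hitting time of zero. The inequality is then immediate.

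The variable $S$ is exponential with mean $\gamma h/2$. The Green function of the killed motion is $\frac2\gamma\min(p,p')$, so $\mathbb EI\le2h/\gamma$ from every starting point. Khas'minskii's lemma gives $\mathbb Ee^{\gamma I/(4h)}\le2$. The Cauchy–Schwarz inequality finishes the proof. ∎

By [16, Definition 2.1 and Theorem 2.2], the system (2) has a continuous solution up to the continuation threshold, and it is unique in law. The set of times at which $W$ meets a force point has Lebesgue measure zero. A force point at $y$ is understood to lie just to the left of $y$. Let $f_t$ be the function (1) with $(W_t,V^j_t)$ in place of $(y,x_j)$.

**Lemma 2.** *We have $\int f_t=\int f+\sqrt\kappa B_t$, and $\tau$ is the hitting time of zero by this Brownian motion. Let $J_h$ be as in Lemma 1 for this motion. There is a constant $C=C(f)$ such that, for all $h>0$ and $t\le\tau$,*
$$\sup_{r\le t}\max\big(|W_r|,|V^1_r|\big)\le C(1+t/h+J_h).\tag{10}$$

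*Proof.* Put $Y_t=\int f_t=W_t+\frac12\sum_j\rho_jV^j_t$. The drifts in (2) cancel in this sum.

On $(V^1_t,W_t)$ the function $f_t$ takes values in a fixed interval $[c_-,c_+]\subset(0,\infty)$. Therefore $c_-(W-V^1)\le Y\le c_+(W-V^1)$, which identifies $\tau$. It also gives
$$x_1-2c_+\int_0^t\frac{dr}{Y_r}\le V^1_t\le W_t\le x_1+\frac{Y_t}{c_-}.$$
Now apply Lemma 1. ∎

### 2.3 The labeled forest

Split $[0,\ell]$ into intervals. By the strong Markov property and the Ray–Knight theorem [18, Chapter XI], the local times accumulated by the corresponding groups of trees are independent squared Bessel processes of dimension zero in the variable $v$.

If $\phi$ is continuous, then $\phi\circ\xi$ is a uniform limit of step functions. It follows that $\nu_v(\phi)=\int\phi\,d\nu_v$ is a continuous martingale in $v$, with
$$d\langle\nu(\phi),\nu(\psi)\rangle_v=\frac4\beta\,\nu_v(\phi\psi)\,dv=\frac\kappa2\,\nu_v(\phi\psi)\,dv.\tag{11}$$
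Put
$$Z_v=\nu_v(\mathbb R)=\frac{L^v_T}\beta,\qquad F_v(z)=1-\int\frac{\nu_v(du)}{z-u}.$$

**Lemma 3.** *Equation (4) defines a Loewner chain $(K_v)$ with*
$$a_1(K_v)=\int_0^vZ_r\,dr,\qquad a_2(K_v)=\int_0^v\Big(\int u\,\nu_r(du)-rZ_r+Z_r^2\Big)dr.\tag{12}$$
*Moreover $\operatorname{rad}K_v\le Ca_1(K_v)+J$ for all $v$, where $C$ is a constant and $J$ has a finite exponential moment.*

*Proof.* For $v<H$ the function $F_v$ maps $\mathbb H$ into itself, and it is positive on $\mathbb R\setminus[x,y+Z_v]$. By the Nevanlinna representation,
$$\frac1{F_v(z)}-1=\int\frac{\hat q_v(du)}{z-u}$$
for a positive measure $\hat q_v$ on $[x,y+Z_v]$. This measure is weakly continuous in $v$. Expanding at infinity shows that it has mass $Z_v$ and first moment $\int u\,d\nu_v+Z_v^2$. Equation (4) is the Loewner equation for $\hat q_v$ translated by $-v$. So (12) follows from (8).

By (11), $\langle Z\rangle_v=\frac\kappa2a_1(K_v)$. Hence $Z_v=Y_{a_1(K_v)}$ for a Brownian motion $Y$ of variance $\kappa/2$, and $v=\int_0^{a_1(K_v)}dr/Y_r$ for $v\le H$. The driving measures up to time $v$ are supported in $[x-v,\,y+\sup_{r\le v}Z_r]$. The bound on the radius now follows from (9) and Lemma 1 with $h=1$. ∎

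### 2.4 The loop equations

We use one input from random matrix theory, the edge loop equations [2, Theorem 3.2]. For every $\beta>0$ there is a random Nevanlinna function $s$ whose measure is $\sum_k\delta_{-\Lambda_k}$. It satisfies $s(\bar w)=\overline{s(w)}$, and $s(w)$ has moments of all orders for $w\notin\mathbb R$. For all $p\ge0$ and $w,z_1,\dots,z_p\notin\mathbb R$,
$$\mathbb E\bigg[\Big(s(w)^2-w+\frac{2-\beta}\beta s'(w)\Big)\prod_{i}s(z_i)+\frac2\beta\sum_i\partial_{z_i}\frac{s(w)-s(z_i)}{w-z_i}\prod_{j\ne i}s(z_j)\bigg]=0.\tag{13}$$
Difference quotients are extended holomorphically to the diagonal.

The next lemma shows in particular that this $s$ has the normalization used in Section 1.2. The argument is due to Bourgade, Mody and Pain [3]; see also [2]. We include the short version that we need.

**Lemma 4.** *For compact $D\subset\mathbb H$, the variable $\sup_D|s|$ has all exponential moments. For each $\delta>0$ there is $c>0$ such that*
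$$\mathbb E\exp\big(c\,|w|\,|s(w)-\sqrt w|\big)\le2\qquad\text{whenever }|w|\ge1\text{ and }\operatorname{Im}w\ge\delta|w|.\tag{14}$$

*Proof.* Put $\eta=\operatorname{Im}w>0$ and $P=s(w)^2-w$. The Nevanlinna representation gives
$$|s'(w)|\le\frac{|s(w)|}\eta,\qquad\Big|\partial_z\frac{s(w)-s(z)}{w-z}\Big|\le\frac{|s(w)|}{\eta^2}\quad\text{for }z\in\{w,\bar w\}.$$
Let $p$ be even. By linearity we may replace the product in (13) by $P^{p/2-1}\bar P^{p/2}$, which is a polynomial in $s(w)$ and $s(\bar w)$. This gives
$$\mathbb E|P|^p\le\frac C\eta\,\mathbb E\big[|s|\,|P|^{p-1}\big]+\frac{Cp}{\eta^2}\,\mathbb E\big[|s|^2|P|^{p-2}\big].$$
By Hölder's inequality, $\|P\|_p\le C\sqrt p\,\|s\|_p/\eta$. Since $|s|\le|P|^{1/2}+|w|^{1/2}$, we obtain
$$\|P\|_p\le C\Big(\frac p{\eta^2}+\frac{\sqrt{p|w|}}\eta\Big).$$
Thus $\|s(w)\|_p=O(\sqrt p)$ locally uniformly in $\mathbb H$. The first claim follows from the mean value inequality and Jensen's inequality.

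If $\eta\ge\delta|w|$, then $|s+\sqrt w|\ge\operatorname{Im}\sqrt w\ge\frac\delta2|w|^{1/2}$. Dividing $P$ by $s+\sqrt w$ gives $\|s-\sqrt w\|_p\le C_\delta\,p/|w|$ for $|w|\ge1$. This proves (14). ∎

## 3 Martingale Relationships for Hulls

In this section, functions of $z$ and $z'$ are formal series in $1/z$ and $1/z'$. Each coefficient is a polynomial in finitely many continuous semimartingales, so Itô's formula applies one coefficient at a time.

**Lemma 5.** *Let $(K_t)$ be an adapted Loewner chain, stopped at a finite stopping time $\tau$. Suppose that $\operatorname{rad}K_t\le Ca_1(K_t)+J$ for all $t\le\tau$, where $J$ has a finite exponential moment. Let $N_t(z)=-\sum_{r\ge1}N^r_tz^{-r}$, where the $N^r$ are continuous local martingales and $N^1\ge0$. Suppose that*
$$N_0(z)=-\int\frac{f(u)\,du}{z-u},\qquad N_\tau(z)=\Big(1-\frac\kappa4\Big)\log g_\tau'(z),\tag{15}$$
$$\langle N(z),N(z')\rangle_t=-\frac\kappa2\log\frac{g_t(z)-g_t(z')}{z-z'}.\tag{16}$$
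*Then $K_\tau$ has type $(\kappa,f)$.*

*Proof.* Condition (a) is assumed. By (16), $\langle N^i,N^j\rangle_t=\frac\kappa2b_{ij}(K_t)$. Hence
$$\mathcal E_t=\exp\Big(-\sum_r\theta_rN^r_t-\frac\kappa4\sum_{i,j}\theta_i\theta_jb_{ij}(K_t)\Big)$$
is a local martingale when finitely many $\theta_r$ are nonzero. We may localize so that the processes involved are bounded, and then differentiate in $\theta$. This shows that the coefficient $M_t$ of any monomial in $\theta_2,\theta_3,\dots$ is a local martingale. It has the form
$$M_t=P_t\,e^{-\theta_1N^1_t-\alpha a_1(K_t)},\qquad\alpha=\kappa\theta_1^2/4,$$
where $P_t$ is a polynomial in the $N^r_t$ and $b_{ij}(K_t)$.

For $k\ge1$, let $\tau_k$ be the minimum of $\tau$ and the time at which $a_1(K_t)$ reaches $k$. Before $\tau_k$ we have $|b_{ij}|\le C_{ij}(k+J)^{i+j}$. Since $\langle N^r\rangle=\frac\kappa2b_{rr}$, the Burkholder–Davis–Gundy inequality gives $\mathbb E\sup_{t\le\tau_k}|P_t|\le Ck^C$. Therefore
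$$\mathbb E\sup_{t\le\tau}|M_t|\le\sum_{k\ge1}Ck^Ce^{-\alpha(k-1)}<\infty,$$
and so $\mathbb EM_\tau=M_0$.

By (15), $N^r_0=\int u^{r-1}f(u)\,du$ and $N^r_\tau=(1-\frac\kappa4)\sum_{i+j=r}b_{ij}$. Substituting these values gives (7). ∎

**Proposition 1.** *For every profile $f$, the hull $K_{\kappa,f}$ has type $(\kappa,f)$.*

*Proof.* Write $G=g_t(z)$ and put
$$N_t(z)=\log(G-W_t)+\frac12\sum_j\rho_j\log(G-V^j_t)+\Big(1-\frac\kappa4\Big)\log g_t'(z).$$
The first two terms add up to $-\int f_t(u)\,du/(G-u)$. So (15) holds, because $f_\tau=0$. Also $N^1_t=\int f_t\ge0$.

By (2),
$$d\log(G-W)=-\frac{\sqrt\kappa\,dB}{G-W}+\Big(\frac{2-\kappa/2}{(G-W)^2}-\sum_j\frac{\rho_j}{(G-W)(W-V^j)}\Big)dt,$$
$$d\log(G-V^j)=\frac{2\,dt}{(G-W)(W-V^j)},\qquad d\log g_t'(z)=-\frac{2\,dt}{(G-W)^2}.$$
The drifts cancel, leaving $dN_t(z)=-\sqrt\kappa\,dB_t/(G-W_t)$. Since
$$\partial_t\log\big(g_t(z)-g_t(z')\big)=-\frac2{(g_t(z)-W_t)(g_t(z')-W_t)},$$
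equation (16) follows. The bound on the radius comes from (9) and (10) with $h=1$. Now apply Lemma 5. ∎

**Proposition 2.** *For every $f$ as in (3), the forest hull has type $(\kappa,f)$.*

*Proof.* Put $G=g_v(z)+v$. Equation (4) then reads $\partial_vG=1/F_v(G)$. Define
$$N_v(z)=\log F_v(G)+\Big(1-\frac\kappa4\Big)\log g_v'(z).$$
Then (15) holds with $\tau=H$, by (3) and because $F_H\equiv1$. Also $N^1_v=Z_v\ge0$.

By (11), $F_v(z)$ is a martingale in $v$, and
$$d\langle F(z),F(z')\rangle_v=\frac\kappa2\int\frac{\nu_v(du)}{(z-u)(z'-u)}\,dv=\frac\kappa2\,\frac{F_v(z)-F_v(z')}{z-z'}\,dv.\tag{17}$$
On the diagonal this equals $\frac\kappa2F_v'(z)\,dv$.

Abbreviate $F=F_v(G)$ and $F'=F_v'(G)$. The motion of $G$ contributes $F'/F^2$ to the drift of $\log F_v(G)$. The Itô correction contributes $-\frac\kappa4F'/F^2$. Differentiating (4) in $z$ gives $\partial_v\log g_v'=-F'/F^2$. Thus $N$ has no drift.

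Finally let $\tilde G=g_v(z')+v$. By (17),
$$\frac{d\langle N(z),N(z')\rangle_v}{dv}=\frac\kappa2\,\frac{F_v(G)-F_v(\tilde G)}{(G-\tilde G)F_v(G)F_v(\tilde G)}=-\frac\kappa2\,\partial_v\log(G-\tilde G).$$
This is (16). The bound on the radius is in Lemma 3, so Lemma 5 applies. ∎

## 4 Proofs of the Distributional Identities

### 4.1 Proofs of Theorem 3 and Theorem 1

*Proof of Theorem 3.* In view of Proposition 1, only uniqueness remains. Let $K$ have type $(\kappa,f)$. For a polynomial $P$ in the $a_r$ and $\alpha>0$, put
$$\Psi_P(\alpha)=\mathbb E\big[Pe^{-\alpha a_1}\big].$$
This is finite and differentiable in $\alpha$ by (a). We show that (7) determines $\Psi_P$ for every monomial $P$, by induction on its weight.

If $P=a_1\tilde P$, then $\Psi_P=-\Psi_{\tilde P}'$, and $\tilde P$ has smaller weight.

Otherwise $P=a_{r_1}\cdots a_{r_m}$ with $m\ge0$ and all $r_i\ge2$. Put $\alpha=\kappa\theta_1^2/4$. The exponent on the left of (7) equals
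$$-\alpha a_1-\frac\kappa2\theta_1\sum_{r\ge2}\theta_ra_r-\Big(1-\frac\kappa4\Big)\sum_{r\ge2}\theta_r\sum_{i+j=r}b_{ij}-\frac\kappa4\sum_{i,j\ge2}\theta_i\theta_jb_{ij}.$$
In the second term, the coefficient of $\theta_r$ has weight $r+1$. In the last two terms, the weight of each coefficient equals the sum of the indices of its $\theta$'s.

Consider the coefficient of $\theta_{r_1}\cdots\theta_{r_m}$ in the exponential. It is $e^{-\alpha a_1}$ times a nonzero multiple of $P$, plus $e^{-\alpha a_1}$ times monomials of strictly smaller weight. Comparing coefficients in (7) therefore determines $\Psi_P(\alpha)$. This completes the induction.

It remains to pass from moments to laws. The finite measure $\mathbb E[e^{-a_1}\mu_K^{\otimes m}]$ on $\mathbb R^m$ has moments of the form $\Psi_P(1)$. It has a finite exponential moment, because (a) gives $\mathbb E[a_1^me^{-a_1+c\operatorname{rad}K}]<\infty$ for small $c>0$. So this measure is determined.

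Hence $\mathbb E[e^{-a_1}\mu_K(\phi)^m]$ is determined for every $m$ and every bounded continuous $\phi$. Since $|\mu_K(\phi)|\le\|\phi\|_\infty a_1$, the variable $\mu_K(\phi)$ has a finite exponential moment under $e^{-a_1}d\mathbb P$. Its law under this measure is therefore determined.

As $\phi$ is arbitrary, the law of $\mu_K$ under $e^{-a_1}d\mathbb P$ is determined. The weight can be removed, because $a_1=\mu_K(\mathbb R)$. ∎

*Proof of Theorem 1.* The two hulls have the same law by Proposition 2 and Theorem 3. For the forest hull, (12) and the occupation time formula give
$$\beta a_1=T,\qquad\beta a_2=\int_0^T\big(\xi(L^0_t)-R_t\big)\,dt+\frac1\beta\int_0^\infty(L^v_T)^2\,dv.\tag{18}$$
This yields (5). ∎

### 4.2 Proofs of Corollary 2 and Corollary 3

*Proof of Corollary 2.* Reflection preserves (a) and replaces $b_{ij}$ by $\tilde b_{ij}=(-1)^{i+j}b_{ij}$. Substitute $\theta_r=\frac4\kappa(-1)^{r-1}\tilde\theta_r$ in (7). Then
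$$\frac\kappa4\theta_i\theta_jb_{ij}=\frac4\kappa\tilde\theta_i\tilde\theta_j\tilde b_{ij},\qquad\Big(1-\frac\kappa4\Big)\theta_{i+j}b_{ij}=\Big(1-\frac4\kappa\Big)\tilde\theta_{i+j}\tilde b_{ij},$$
and $\theta_r\int u^{r-1}f=\tilde\theta_r\int u^{r-1}\tilde f$. So the reflected hull has type $(16/\kappa,\tilde f)$. Apply Theorem 3. ∎

*Proof of Corollary 3.* Let $\beta\le2$ and $f=1_{(0,\varepsilon)}$. Then $\tilde f=\frac\beta21_{(-\varepsilon,0)}\le1$, so Theorem 1 applies to both hulls in Corollary 2. Their parameters are $\beta$ and $4/\beta$. All labels are at most $\varepsilon$ in absolute value. For the first hull, (18) gives
$$\frac{a_2}{a_1^{3/2}}=-\frac{\sqrt\beta}{T^{3/2}}\Big(\int_0^TR_t\,dt-\frac1\beta\int_0^\infty(L^v_T)^2dv\Big)+O\big(\varepsilon a_1^{-1/2}\big).$$

Condition on $a_1\ge1$, that is $T\ge\beta$, and let $\varepsilon\to0$. The probability of this event is asymptotic to the probability that some excursion lasts at least $\beta$. So, up to an error tending to zero in total variation, the conditioned forest consists of one such Itô excursion and an independent unconditioned forest. The duration, height and local times of the latter tend to zero in probability. By Brownian scaling, $a_2/a_1^{3/2}$ converges in law to $-\sqrt\beta X_\beta$.

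For the second hull, the same argument gives the limit $-\frac2{\sqrt\beta}X_{4/\beta}$. Reflection fixes $a_1$ and changes the sign of $a_2$. Therefore $X_\beta\overset d=-\frac2\beta X_{4/\beta}$, which says that
$$A-cQ\overset d=Q-cA\qquad\text{for all }c=2/\beta\ge1.$$

The variable $A$ has all exponential moments, and $Q\overset d=A$ by Jeulin's identity (see [10]). The $m$th moments of the two sides are polynomials in $c$. Comparing coefficients gives $\mathbb E[A^jQ^k]=\mathbb E[Q^jA^k]$ for all $j,k$. These moments determine the joint law. ∎

## 5 Proof of the Airy$_\beta$ Identity

Fix the weights $\rho_j$. Let $\Phi$ be the product inside the left-hand expectation in (6), and put $U(y,x_1,\dots,x_n)=\mathbb E\Phi$. Since $w'(u)=e^{5\pi i/6}$, equation (1) gives
$$\Phi=\exp\Big(\frac\beta2\,e^{5\pi i/6}\int f(u)\,s(w(u))\,du\Big).\tag{19}$$
By Lemma 4, $U$ is smooth in $(y,x_1,\dots,x_n)$ and holomorphic in $\lambda$ as long as all the points $w(y),w(x_j)$ lie in $\mathbb H$. This includes configurations in which points coincide. We may differentiate under the expectation.

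The following equation is of the kind derived in [6, 2, 19], here with arbitrary exponents at the points $x_j$.

**Lemma 6.** *If $y\ne x_j$ for all $j$, then*
$$\frac\kappa2\partial_y^2U+\sum_j\frac{\rho_j\,\partial_yU-2\,\partial_{x_j}U}{y-x_j}=\beta(\lambda+iy)\,U.\tag{20}$$

*Proof.* Write $w=w(y)$ and $w_j=w(x_j)$. By (19), $\Phi=\exp(\int s\,d\pi)$ for a finite complex measure $\pi$ on a segment in $\mathbb H$. For every holomorphic $\phi$ on $\mathbb H$, this measure satisfies
$$\int\phi'\,d\pi=\frac\beta2\Big(\phi(w)+\frac12\sum_j\rho_j\phi(w_j)\Big).$$
Integrate (13) against $\pi^{\otimes p}/p!$ and sum over $p$, which Lemma 4 permits. Using the last display with $\phi(z)=\frac{s(w)-s(z)}{w-z}$, we obtain
$$\mathbb E\Big[\Big(s(w)^2+\frac2\beta s'(w)-w+\sum_j\frac{\rho_j}2\,\frac{s(w)-s(w_j)}{w-w_j}\Big)\Phi\Big]=0.$$
On the other hand,
$$\partial_w\Phi=\frac\beta2s(w)\Phi,\qquad\partial_w^2\Phi=\frac{\beta^2}4\Big(s(w)^2+\frac2\beta s'(w)\Big)\Phi,\qquad\partial_{w_j}\Phi=\frac{\beta\rho_j}4s(w_j)\Phi.$$
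Substituting and multiplying by $\beta$ gives
$$\frac4\beta\partial_w^2U+\sum_j\frac{\rho_j\partial_wU-2\partial_{w_j}U}{w-w_j}=\beta w\,U.$$
Finally change variables, using $4/\beta=\kappa/2$ and $w'(y)^2w(y)=\lambda+iy$. ∎

The left side of (20) is the generator of (2). We cannot simply run the SLE until $\tau$, because the points $w(V^j_t)$ may leave $\mathbb H$. Instead we stop it early and show that the resulting error decays too fast to be nonzero.

*Proof of Theorem 2.* Let $\Delta(\lambda)$ be the difference of the two sides of (6). It is holomorphic on the convex domain where $\operatorname{Re}\lambda>0$ and $w(x_1)\in\mathbb H$. Consider the sector
$$\Sigma=\{\lambda:\ -\pi/4\le\arg\lambda\le5\pi/12\},$$
whose opening is $2\pi/3$. All points of $\Sigma$ of large modulus lie in that domain. We claim that
$$|\Delta(\lambda)|\le Ce^{-c|\lambda|^{3/2}}\qquad\text{for all large }\lambda\in\Sigma.\tag{21}$$

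Fix $\varepsilon\in(0,\frac18]$ and let
$$\sigma=\inf\{t:\max(|W_t|,|V^1_t|)\ge\varepsilon|\lambda|\}.$$
For $\lambda\in\Sigma$ and $|u|\le\varepsilon|\lambda|$, we have $\operatorname{Im}w(u)\ge|\lambda|/8$ and $|\lambda|/2\le|w(u)|\le2|\lambda|$. So (14) applies to $w(u)$ with $\delta=1/16$.

For every $w\in\mathbb H$ we have $\operatorname{Re}(e^{5\pi i/6}\sqrt w)<0$. Since $f_t\ge0$, formula (19) and Jensen's inequality give, for $t\le\sigma\wedge\tau$,
$$|U(W_t,V_t)|\le\sup_{|u|\le\varepsilon|\lambda|}\ \mathbb E\exp\Big(\frac\beta2\,m\,\big|s(w(u))-\sqrt{w(u)}\big|\Big)\Big|_{m=\int f_t}.$$
Here $\int f_t\le2c_+\varepsilon|\lambda|$, with $c_+$ as in the proof of Lemma 2. Choose $\varepsilon$ small enough, independently of $\lambda$, that (14) bounds the right side by $2$.

By Itô's formula and Lemma 6, the process
$$U(W_t,V_t)\exp\Big(-\beta\int_0^t(\lambda+iW_r)\,dr\Big),\qquad t\le\sigma\wedge\tau,$$
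is a local martingale. The collision times play no role, since they have measure zero and $U$ is smooth there. The process is bounded, so it is a martingale.

At time $\tau$ all the points coincide, and $U=1$. Optional stopping therefore gives
$$|\Delta(\lambda)|\le3\,\mathbb E\big[e^{-\beta\sigma\operatorname{Re}\lambda};\ \sigma<\tau\big].$$

Now apply (10) with $h=|\lambda|^{-1/2}$. On $\{\sigma<\tau\}$ we have $\varepsilon|\lambda|\le C(1+\sigma/h+J_h)$. For large $\lambda$ this forces either $\sigma\ge c|\lambda|^{1/2}$ or $J_h/h\ge c|\lambda|^{3/2}$.

In the first case $\sigma\operatorname{Re}\lambda\ge c'|\lambda|^{3/2}$, because $\operatorname{Re}\lambda\ge|\lambda|\cos(5\pi/12)$ on $\Sigma$. The second case has probability at most $2e^{-c'|\lambda|^{3/2}}$ by Lemma 1. This proves (21).

For large $r_0$, the map $z\mapsto e^{i\pi/12}(r_0+z^{2/3})$ sends the closed right half-plane into the part of $\Sigma$ where (21) holds. Composing $\Delta$ with this map gives a bounded holomorphic function $\tilde\Delta$, continuous up to the boundary, with $|\tilde\Delta(z)|\le Ce^{-c|z|}$.

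A bounded holomorphic function on the right half-plane that is not identically zero satisfies
$$\int_{\mathbb R}\frac{\log|\tilde\Delta(it)|}{1+t^2}\,dt>-\infty .$$
Our bound makes this integral equal to $-\infty$. Hence $\tilde\Delta\equiv0$, and $\Delta$ vanishes on its whole domain by the identity theorem. ∎

Corollary 1 follows from (5) and (6) with $f=1_{(0,\ell/\beta)}$, for which every label is $0$.
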